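\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\GL{\operatorname{GL}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Tot{\operatorname{Tot}}
\def\DR{\operatorname{DR}}
\def\AV{\operatorname{AV}}
\def\gr{\operatorname{gr}}
\def\pr{\operatorname{pr}}
\def\Re{\operatorname{Re}}
\def\an{\mathrm{an}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cZ{\mathcal{Z}}
\def\Db{\mathcal{D}b}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fk{\mathfrak{k}}
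\def\fs{\mathfrak{s}}
\def\bG{\mathbf{G}}
\def\bH{\mathbf{H}}
\def\bK{\mathbf{K}}
\def\bL{\mathbf{L}}

\begin{document}

\title[Comparison for reductive subgroups]{A comparison theorem for arbitrary reductive subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a reductive subgroup of a real linear reductive group $G$, stable under the Cartan involution that defines
the maximal compact subgroup $K$. We impose no sphericity or finiteness condition. For every Casselman--Wallach
representation $V$ of $G$ and every $i\geq 0$, we prove that $H_i(\fh,V_K)$ injects into the Hausdorff quotient of
$H_i(\fh,V)$, and likewise for relative homology. In particular $V_K\cap\overline{\fh V}=\fh V_K$. It follows that, for
every Casselman--Wallach representation $W$ of $H$, the continuous intertwining operators $V\to W$ are dense among the
$(\fh,K\cap H)$-homomorphisms of the underlying Harish-Chandra modules. Hence algebraic and smooth branching
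multiplicities are always equal, and automatic continuity holds exactly when they are finite.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}

\tableofcontents

\section*{Introduction}

An admissible representation of finite length of a real reductive group $G$ has an algebraic form and a smooth form. The
first is its Harish-Chandra module $V_K$, where $K$ is a maximal compact subgroup. The second is its Casselman--Wallach
globalization $V$, a smooth Fr\'echet representation of moderate growth. By the theorem of Casselman and Wallach
(\cite{Casselman}, \cite[Chapter 11]{Wallach2}, \cite{Bernstein-Krotz}), the functor $V\mapsto V_K$ is an equivalence of
categories. After restriction to a subgroup, admissibility is usually lost and that theorem no longer applies. So every
restriction problem has an algebraic version and a smooth version, and one wants to know whether they have the same
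answer. For the nilradical $\mathfrak{n}$ of a minimal parabolic subalgebra they do. Casselman's automatic continuity
theorem gives $V_K/\mathfrak{n}V_K=V/\overline{\mathfrak{n}V}$, and his comparison theorem gives
$H_i(\mathfrak{n},V_K)=H_i(\mathfrak{n},V)$ (\cite{Hecht-Taylor}, \cite{Li-Liu-Yu}).

This paper treats reductive subgroups. Let $H\subset G$ be any algebraic reductive subgroup stable under the Cartan
involution, and put $K_H=K\cap H$. The homology of $\fh$ is now infinite-dimensional in general, and the example
$H=\{1\}$ shows that the smooth homology can at best be a completion of the algebraic one. Write $\overline{H}_i$ for
cycles modulo the closure of the boundaries. Our main result (Theorem \ref{T:comparison}) is that the maps
\begin{equation}\label{Eq:main}
\begin{aligned}
H_i(\fh,V_K)&\longrightarrow\overline{H}_i(\fh,V),\\
H_i(\fh,K_H;V_K)&\longrightarrow\overline{H}_i(\fh,K_H;V)
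\end{aligned}
\end{equation}
are injective for all $V$ and all $i\geq0$. In degree zero the image is clearly dense, so $V/\overline{\fh V}$ is a
Fr\'echet completion of $V_K/\fh V_K$.

This settles the comparison of algebraic and smooth branching multiplicities (Theorem \ref{T:branching}). Let $W$ be a
Casselman--Wallach representation of $H$. Any $(\fh,K_H)$-homomorphism $V_K\to W_{K_H}$ agrees, on any prescribed
finite-dimensional subspace, with a continuous $H$-homomorphism $V\to W$. Therefore
\begin{equation}\label{Eq:mult}
\dim\Hom_H(V,W)=\dim\Hom_{\fh,K_H}(V_K,W_{K_H})\quad\text{in }\mathbb{Z}_{\geq0}\cup\{\infty\}.
\end{equation}
All algebraic homomorphisms are continuous if and only if this number is finite. We give two applications. The algebraic
and smooth correspondences attached to a pair of commuting reductive subgroups coincide, which covers the theta
correspondences in linear exceptional groups (Corollary \ref{C:theta}). Also, a condition on the associated variety of $V$
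forces every irreducible Casselman--Wallach representation of $H$ to be a quotient of $V$ (Theorem \ref{T:existence}). We
do not prove that $H_i(\fh,V)$ is Hausdorff, or that the maps \eqref{Eq:main} have dense image for $i>0$.

Here is an outline of the proof. We cannot proceed by estimating a given algebraic functional, because in general most of
them are discontinuous. Instead we construct enough continuous ones. We realize $V_K$ as a direct summand of a regular
holonomic $\cD$-module $M$ on the complex group $X=\bG$. The $\fh$-cohomology of $V_K$ is then a direct summand of a direct
image along $Z\times X\to X$, where $Z$ is $\bH$ or $\bK_H\backslash\bH$. This direct image is regular holonomic, however
large the cohomology is. By a theorem of Kashiwara \cite{Kashiwara}, regular holonomic modules have enough distribution
solutions. We deduce that each nonzero cohomology class is detected by an integral of distributions over a
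compactification of $Z$ (Proposition \ref{P:detect}). That integral is a sum of values at $s=0$ of integrals over $Z$
with a convergence factor $|f|^{2s}$ (Proposition \ref{P:regular}). Using Mostow's decomposition of $\bH$, we express the
integrands through matrix coefficients of $V$ on the real group (Proposition \ref{P:coefficient}). Finally, such integrals
of matrix coefficients continue meromorphically as continuous functionals on $V$ (Proposition \ref{P:continuation}).

Earlier comparison results concern special subgroups. After the minimal parabolic case treated by Hecht and Taylor and by
Li, Liu and Yu, Casselman's conjecture for all real parabolic subgroups was proved by Xiao and Yu \cite{Xiao-Yu}, building
on \cite{CWYZ}. They also report a different proof by H.~Xue. Automatic continuity for symmetric subgroups is due to van den
Ban and Delorme and to Brylinski and Delorme (\cite{Ban-Delorme}, \cite{Brylinski-Delorme}). The question for other subgroups
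is discussed in \cite[\S 11.2]{Bernstein-Krotz}, and for real spherical subgroups in \cite{AGKL}. Bao and Sun
\cite{Bao-Sun} compare the algebraic and smooth versions of the classical theta correspondence. See \cite{Kobayashi} for
the smooth branching problem in general. To our knowledge, \eqref{Eq:main} and \eqref{Eq:mult} are new for general
reductive pairs.

Several ideas in the proof come from elsewhere. Holonomic modules were applied to restriction problems on the algebraic side
by W.-W.~Li \cite{Li} and Kitagawa \cite{Kitagawa}. Our direct image is the geometric form of the Zuckerman functor (see
\cite{Milicic-Pandzic}). Schmid and Vilonen \cite{Schmid-Vilonen} integrate distribution-valued pairings of $\cD$-modules to
obtain forms on Harish-Chandra modules that are invariant under a compact real form; see also \cite{Davis-Vilonen}. We use
their construction in a family over $Z$. The passage from the complex group to the real group in Lemma \ref{L:FJ} is a form
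of Flensted-Jensen's duality \cite{Flensted-Jensen}.

\smallskip

\noindent\textbf{Notation and conventions.} A \emph{real linear reductive group} is a subgroup $G\subset\GL(n,\R)$ that is
stable under transposition and open in the group of real points of an algebraic subgroup. A \emph{reductive subgroup} is a
subgroup with the same two properties. By \cite{Mostow1}, every pair of algebraic reductive groups $H\subset G$ can be put
in this form. Set $\theta(g)={}^tg^{-1}$ and $K=G\cap\mathrm{O}(n)$, and let $\fg_0=\fk_0\oplus\fs_0$ be the Cartan
decomposition. Dropping the subscript $0$ means complexification. Boldface letters denote Zariski closures in
$\GL(n,\C)$. The compact form $G_c=\bG\cap\mathrm{U}(n)$ has Lie algebra $\fk_0+\sqrt{-1}\fs_0$.

Let $\cZ(\fg)$ be the centre of $\cU(\fg)$, and let $u\mapsto u^t$ be the anti-automorphism equal to $-1$ on $\fg$. When a
complex group acts on a manifold, $\ell_\xi$ is the holomorphic vector field with
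$\ell_\xi F(x)=\frac{d}{dt}F(e^{-t\xi}x)|_{t=0}$ for holomorphic $F$. On the group itself we also have
$r_\xi F(x)=\frac{d}{dt}F(xe^{t\xi})|_{t=0}$.

Varieties are quasi-projective over $\C$ unless called real. On an affine variety we identify a quasi-coherent module with
its global sections. Our reference for standard facts on $\cD$-modules is \cite{HTT}. A \emph{test density} is a smooth
compactly supported density. Distributions are functionals on test densities, so smooth functions are distributions.

\section{Hermitian duality of regular holonomic modules}\label{S:duality}

This section recalls Kashiwara's theorem and records two consequences of it.

Let $X$ be a complex manifold and $\Db_X$ its sheaf of distributions. Both a holomorphic differential operator $B$ and its
conjugate $\bar B$ act on $\Db_X$. For a $\cD_X$-module $\cP$, put
\[\cP^\dagger=\mathcal{H}om_{\overline{\cD}_X}(\overline{\cP},\Db_X).\]
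Its sections are the additive morphisms $T:\cP\to\Db_X$ with $T(Bm)=\bar B\,T(m)$. It is a $\cD_X$-module through the
action on the values of $T$. The pairing $S(m,T)=\overline{T(m)}$ satisfies
\begin{equation}\label{Eq:sesqui}
S(Am,Bm')=A\bar B\,S(m,m')\qquad(A,B\in\cD_X).
\end{equation}

\begin{theorem}[Kashiwara \cite{Kashiwara}]\label{T:Kashiwara}
Let $\cP$ be a regular holonomic $\cD_X$-module. Then $\mathcal{E}xt^j_{\overline{\cD}_X}(\overline{\cP},\Db_X)=0$ for
$j>0$, the module $\cP^\dagger$ is regular holonomic, and $S$ identifies $\cP$ with $\cP^{\dagger\dagger}$.
\end{theorem}

So $\dagger$ is an exact anti-equivalence on regular holonomic modules, and it preserves supports. Suppose that a pairing
$\cP\times\cP'\to\Db_X$ of such modules satisfies \eqref{Eq:sesqui} and has zero kernel on both sides. Then it identifies
$\cP'$ with $\cP^\dagger$, because $\dagger$ takes the cokernel of $\cP'\to\cP^\dagger$ to the kernel of
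$\cP\to\cP'^{\dagger}$.

Now let $X$ be a smooth variety. By the Riemann--Hilbert correspondence, analytification is exact and fully faithful on
algebraic regular holonomic modules, and it is an equivalence when $X$ is projective. Any such module $\cP$ extends to a
regular holonomic module on a smooth projective compactification. Hence $(\cP^{\an})^\dagger$ is the analytification of a
unique algebraic regular holonomic module, which we call $\cP^\dagger$. This again gives an exact anti-equivalence, and it
commutes with restriction to open subsets.

\begin{lemma}\label{L:pullback}
Let $f:X'\to X$ be a smooth morphism and let $\cP$ be regular holonomic on $X$. Then the pairing
\[(\varphi\otimes m,\varphi'\otimes m')\longmapsto\varphi\,\overline{\varphi'}\,f^*S(m,m')\]
identifies $f^*(\cP^\dagger)$ with $(f^*\cP)^\dagger$.
\end{lemma}

\begin{proof}
It is enough to show that both kernels vanish after analytification. By symmetry we treat the left one. Locally $f$ is a
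projection $(t,x)\mapsto x$. A germ $m$ of $f^*\cP$ at $(0,x)$ lies in $f^*\mathcal{F}$ for some $\cO$-coherent subsheaf
$\mathcal{F}\subset\cP$, and it has Taylor coefficients $m_\alpha\in\mathcal{F}_x$ with respect to $t$. Its pairing with
$1\otimes m'$ is a distribution in $x$ that depends holomorphically on $t$, with Taylor coefficients $S(m_\alpha,m')$. If
$m$ is in the kernel, then every $m_\alpha$ is zero, and $m=0$ by Krull's intersection theorem.
\end{proof}

\begin{lemma}\label{L:equivariant}
Let a connected linear algebraic group $\bK$ act on a smooth affine variety $X$, and let $M$ be a $\bK$-equivariant regular
holonomic $\cD(X)$-module. Then the action of $\fk$ on $M^\dagger$ integrates to an algebraic action of $\bK$, and
\[k\cdot S(m,m')=S(km,km')\qquad(k\in\bK,\ m\in M,\ m'\in M^\dagger).\]
\end{lemma}

\begin{proof}
Let $a,\pr:\bK\times X\to X$ be the action and the projection. Equivariance gives $a^*M\cong\pr^*M$ as $\cD$-modules, so
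$a^*M^\dagger\cong\pr^*M^\dagger$ by Lemma \ref{L:pullback}. The injection $m'\mapsto1\otimes m'$ of $M^\dagger$ into
$a^*M^\dagger$ carries the action of $\xi\in\fk$ to that of the vector field $\ell_\xi$ on the factor $\bK$. On
$\pr^*M^\dagger=\cO(\bK)\otimes M^\dagger$ these vector fields act only on $\cO(\bK)$. This proves the first assertion. By
\eqref{Eq:sesqui}, the real vector field $\ell_\xi+\overline{\ell_\xi}$ sends $S(m,m')$ to $S(\xi m,m')+S(m,\xi m')$. So
$k^{-1}\cdot S(km,km')$ has zero derivative in $k$, which proves the second.
\end{proof}

\section{Integration along a projective fibre}\label{S:fibre}

Let $X$ and $Z$ be smooth connected affine varieties, and put $d=\dim Z$. Choose a smooth projective compactification $Y$ of
$Z$ whose boundary is a divisor. Let $\cP_0$ be a regular holonomic module on $Z\times X$ and let $\cP$ be its direct image
on $Y\times X$. The goal of this section is to detect the cohomology of the relative de Rham complex
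\[\DR^\bullet=\Gamma(Z\times X,\Omega_Z^\bullet\otimes\cP_0)=\Gamma(Y\times X,\Omega_Y^\bullet\otimes\cP)\]
by regularized integrals over $Z$. The differential of this complex is $\cO(X)$-linear.

Fix a dense space $\cT$ of test densities on $X$ that is stable under the transposes of the operators $\bar B$,
$B\in\cD(X)$. An \emph{elementary functional} on $\DR^i$ is one of the form
\begin{equation}\label{Eq:elementary}
b\longmapsto\langle S(\iota b,m'),\phi\boxtimes\omega\rangle,
\end{equation}
where
\begin{itemize}
\item $U\subset Y$ is a nonempty affine open set on which the boundary has an equation $f\in\cO(U)$;
\item $\iota$ is contraction with an algebraic $i$-vector field on $U$;
\item $m'\in\Gamma(U\times X,\cP^\dagger)$;
\item $\phi$ is a test density on $U$, and $\omega\in\cT$.
\end{itemize}

The next proposition is a form of the known compatibility of Hermitian duality with proper direct images. We prove it in
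the shape that we need.

\begin{proposition}\label{P:detect}
Let $c\in\DR^i$ be closed and not exact. Then some finite sum $\eta$ of elementary functionals vanishes on all exact
elements and satisfies $\eta(c)\neq0$.
\end{proposition}

\begin{proof}
Since $X$ is affine, every coherent sheaf on $Y\times X$ is a quotient of the pullback of a vector bundle on $Y$. So there
is a resolution
\[\cdots\to\cQ_1\to\cQ_0\to\cP^\dagger\to0,\qquad\cQ_p=\cD_{Y\times X}\otimes_{\cO_Y}\cE_p,\]
with algebraic vector bundles $\cE_p$ on $Y$. Analytify and apply $\dagger$. By Theorem \ref{T:Kashiwara}, we get a
resolution of $\cP^{\an}$ by the fine sheaves $\cQ_p^\dagger=\Db_{Y\times X}\otimes\overline{\cE_p^*}$.

For $x\in X$, consider the double complex of germs along the fibre,
\[A_x^{p,q}=\Gamma(Y\times\{x\},\Omega^q_Y\otimes\cQ_p^\dagger).\]
Its differential in $q$ is $\partial_Y$. The quasi-coherent sheaves $\Omega^q_Y\otimes\cP$ have no higher cohomology, because
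$Z\times X$ is affine. Relative GAGA applies to them, since they are unions of coherent sheaves and the fibre is compact.
Thus $A_x^{\bullet,q}$ is a resolution of $\cO^{\an}_{X,x}\otimes_{\cO(X)}\DR^q$, and
\[H^i(\Tot A_x)=\cO^{\an}_{X,x}\otimes_{\cO(X)}H^i(\DR^\bullet).\]
By faithful flatness of $\cO^{\an}_{X,x}$ over $\cO_{X,x}$, the element $c\in A_x^{0,i}$ has nonzero class for some $x$.

Put $D=\cD(X)$. The sheaf $\mathcal{A}_Y^{d,d-q}$ of smooth $(d,d-q)$-forms is a right $\cD_Y$-module by transposition.
Regard $\cQ_p$ as the sheaf $D\otimes_\C(\cD_Y\otimes\cE_p)$ on $Y$, and put
\[B_{p,q}=\Gamma(Y,\mathcal{A}_Y^{d,d-q}\otimes_{\cD_Y}\cQ_p)=D\otimes_\C\mathcal{A}^{d,d-q}(Y,\cE_p).\]
With $\bar\partial$ and the differential of $\cQ_\bullet$, this is a double complex of free $D$-modules. By Dolbeault's
theorem and GAGA, $N_j=H_j(\Tot B)$ is the cohomology in degree $d-j$ of the direct image of $\cP^\dagger$ on $X$. In
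particular each $N_j$ is regular holonomic.

Pair $T\in A_x^{p,q}$ with $\beta\otimes m\in B_{p,q}$ by the fibre integral
\[\int_YT(m)\wedge\bar\beta\in\Db_{X,x}.\]
This is well defined by the definition of transposition. By Stokes' theorem it gives, with the usual signs, a morphism of
double complexes
\begin{equation}\label{Eq:double}
A_x\longrightarrow\Hom_{\overline D}(\overline B,\Db_{X,x}).
\end{equation}
Fix $p$. The Green operator of Hodge theory on $Y$ acts on currents with distribution parameters in $X$. So the two sides
of \eqref{Eq:double} have $q$-th cohomology
\[\overline{H^q(Y,\cE_p^*)}\otimes\Db_{X,x}\qquad\text{and}\qquad
\overline{H^{d-q}(Y,\Omega_Y^d\otimes\cE_p)}{}^{\,*}\otimes\Db_{X,x}.\]
The induced map is an isomorphism by Serre duality. Both double complexes lie in the first quadrant, so \eqref{Eq:double} is
a quasi-isomorphism of total complexes. By Theorem \ref{T:Kashiwara}, the higher groups
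$\Ext_{\overline D}(\overline{N_j},\Db_{X,x})$ vanish. Therefore
\[H^i(\Tot A_x)\cong\Hom_{\overline D}(\overline{N_i},\Db_{X,x}).\]

It follows that some cycle $\psi$ of degree $i$ in $\Tot B$ has nonzero pairing with $c$ at some $x$. Use a partition of
unity to write the component of $\psi$ in $B_{0,i}$ as a finite sum $\sum\beta_\alpha\otimes m_\alpha$. Here $\beta_\alpha$
has compact support in an affine open set $U_\alpha$ on which the boundary has an equation and $\Omega_Y^1$ is trivial, and
$m_\alpha\in\Gamma(U_\alpha\times X,\cQ_0)$. Let $m'_\alpha$ be the image of $m_\alpha$ in $\cP^\dagger$. For $b\in\DR^i$
put
\[I(b)=\sum_\alpha\int_YS(b,m'_\alpha)\wedge\bar\beta_\alpha\in\Db_X(X).\]
At every point of $X$, the germ of $I(b)$ is the pairing of $b$ with the cycle $\psi$. So $I$ vanishes on exact elements,
and $I(c)\neq0$. Choose $\omega\in\cT$ with $\langle I(c),\omega\rangle\neq0$, and put $\eta(b)=\langle I(b),\omega\rangle$.
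Expanding $b$ in an algebraic frame on each $U_\alpha$ writes $\eta$ as a sum of elementary functionals.
\end{proof}

Call the elementary functional \eqref{Eq:elementary} \emph{regular} if the following holds for every
$m\in\Gamma(U\times X,\cP)$. The function
\[s\longmapsto\langle|f|^{2s}S(m,m'),\phi\boxtimes\omega\rangle,\]
defined for $\Re s\gg0$, continues meromorphically to $\Re s>-1$. Moreover, it is holomorphic at $s=0$ with value
$\langle S(m,m'),\phi\boxtimes\omega\rangle$.

\begin{proposition}\label{P:regular}
Every elementary functional is a finite sum of regular ones.
\end{proposition}

\begin{proof}
Put $D=\cD(U\times X)$ and $P=\Gamma(U\times X,\cP)$. The function $f$ acts invertibly on $P$. We first find
$m_1,\dots,m_r\in P$ such that every $m\in P$ satisfies an equation
\begin{equation}\label{Eq:b}
b(s)\,mf^s=\sum_\alpha A_\alpha(s)(m_\alpha f^s),\qquad b(0)\neq0,
\end{equation}
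in $P[s]f^s$, with $b\in\C[s]$ and $A_\alpha\in D[s]$. Let $n_1,\dots,n_r$ generate $P$. The elements $f^{-l}n_\alpha f^s$
($l\geq0$) generate $P[s]f^s$ over $D[s]$. As $P$ is holonomic, Bernstein's functional equation gives nonzero polynomials
$b_\alpha$ with
\[b_\alpha(s-l)\,f^{-l}n_\alpha f^s\in D[s]\,f^{-l+1}n_\alpha f^s\qquad(l\in\mathbb{Z}).\]
Choose $l_0$ such that $b_\alpha(-l)\neq0$ for all $\alpha$ and all $l>l_0$. Then the elements $m_\alpha=f^{-l_0}n_\alpha$
have the required property.

Let $m_1',\dots,m_t'$ generate $P^\dagger$. Let $O$ be a relatively compact open neighbourhood of the support of
$\phi\boxtimes\omega$. Choose $N$ so that all the $S(m_\alpha,m'_j)$ have order at most $N-2$ on $O$. By \eqref{Eq:sesqui}
and \eqref{Eq:b}, for $\Re s\gg0$ we have on $O$
\[b(s)\,|f|^{2s}S(m,f^Nm_j')=\sum_\alpha A_\alpha(s)\bigl(|f|^{2s}\bar f^NS(m_\alpha,m_j')\bigr).\]
For $\Re s>-1$, the functions $|f|^{2s}\bar f^N$ form a holomorphic family of class $C^{N-2}$. So the right side is
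holomorphic there. Its value at $s=0$ is $b(0)S(m,f^Nm_j')$. Hence every elementary functional built from $f^Nm_j'$ and a
test density supported in $O$ is regular.

The module $P$ has no nonzero submodule supported on $f=0$. By duality, $P^\dagger$ has no nonzero quotient supported
there. So the elements $f^Nm_j'$ also generate $P^\dagger$, and $m'=\sum_jB_jf^Nm_j'$ with $B_j\in\cD(U)\otimes\cD(X)$.
Transposing each $\bar B_j$ onto $\phi\boxtimes\omega$ gives a finite sum of densities $\phi'\boxtimes\omega'$ supported in
$O$, with $\omega'\in\cT$. This proves the proposition.
\end{proof}

\section{Harish-Chandra modules and distributions on the complex group}\label{S:HC}

In this section and the next, $G$ is connected, $H$ is a connected reductive subgroup, and $(\pi,V)$ is a Casselman--Wallach
representation of $G$. Let $X=\bG$, with $\bG$ acting by left translation. A $\cD(X)$-module is a $\fg$-module through
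$\ell$. Note that $\ell(z)=r(z^t)$ for $z\in\cZ(\fg)$.

The first lemma is a version of Beilinson--Bernstein localization. It allows singular and generalized infinitesimal
characters.

\begin{lemma}\label{L:summand}
The $(\fg,K)$-module $V_K$ is a direct summand of a $\bK$-equivariant regular holonomic $\cD(X)$-module $M$.
\end{lemma}

\begin{proof}
We may assume that $V_K$ is killed by a power $J$ of a maximal ideal of $\cZ(\fg)$. Let $\mathbf{B}$ be a Borel subgroup of
$\bG$, with Lie algebra $\mathfrak{b}=\mathfrak{t}+\mathfrak{n}$. Define $\gamma:\cZ(\fg)\to\cU(\mathfrak{t})$ by
$z^t-\gamma(z)\in\cU(\fg)\mathfrak{n}$. By the theorems of Harish-Chandra and Chevalley,
$\cU(\mathfrak{t})/\gamma(J)\cU(\mathfrak{t})$ is free of finite rank over the local ring $\cZ(\fg)/J$. It is a product of
local rings indexed by one orbit of the shifted Weyl group action on $\mathfrak{t}^*$. Choose a weight $\mu$ in this orbit
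that is maximal for the order defined by $\mathfrak{n}$, and let $R$ be the corresponding factor. Then $R$ is a nonzero free
$\cZ(\fg)/J$-module.

For a finite-dimensional $\mathfrak{t}$-module $F$ whose only generalized weight is $\mu$, put
\[\mathcal{B}(F)=\cD(X)\otimes_{r(\cU(\mathfrak{b}))}F=\cO(X)\otimes\bigl(\cU(\fg)\otimes_{\cU(\mathfrak{b})}F\bigr).\]
This is a left $\cD(X)$-module, and a right $\cU(\fg)$-module through right multiplication by $\ell$. Under the left action of
$r(\fg)$, it is a direct sum of modules with finite Verma filtrations. So $r(\cZ(\fg))$ and $r(\mathfrak{t})$ act locally
finitely. Let $\mathcal{B}(F)_0$ be their joint generalized eigenspace for the character by which they act on a highest weight
vector of weight $\mu$. It is an exact functor of $F$. It is also a direct summand of $\mathcal{B}(F)$ as a bimodule over
$\ell(\cU(\fg))$.

Since $\mu$ is maximal, $\mathcal{B}(F)_0$ is the space of $r(\mathfrak{n})$-invariant vectors of generalized weight $\mu$. For
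$F=\C_\mu$ this is the algebra of global twisted differential operators on $\bG/\mathbf{B}$. By \cite{Beilinson-Bernstein},
that algebra is the corresponding central quotient of $\cU(\fg)$. In other words, the map
\[\cU(\fg)\otimes_{\cZ(\fg)}F\longrightarrow\mathcal{B}(F)_0,\qquad u\otimes w\longmapsto\ell(u)\otimes w,\]
is bijective for $F=\C_\mu$. The left side is exact in $F$, because $\cU(\fg)$ is free over its centre. So the map is
bijective for all $F$.

Put $M=\mathcal{B}(R)\otimes_{\cU(\fg)}V_K$. This is a finitely generated $\bK$-equivariant $\cD(X)$-module. It has the direct
summand $R\otimes_{\cZ(\fg)}V_K$, which is a sum of one or more copies of $V_K$. It also has a finite filtration by quotients
of $\mathcal{B}(\C_\mu)\otimes_{\cU(\fg)}V_K$. The latter module is coherent, and it is equivariant for
$\bK\times\mathbf{B}$ up to the twist $\mu$. This group has finitely many orbits on $X$, and the twist comes from a regular
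connection on a torus. Such twisted equivariant modules are regular holonomic (\cite{Hotta}; see
\cite[Theorem 11.6.1]{HTT} for the untwisted case). Hence $M$ is regular holonomic.
\end{proof}

Fix such a module $M$, with its pairing $S:M\times M^\dagger\to\Db_X(X)$. From now on $\cT$ is the space of $G_c$-finite test
densities on $X$. It is dense. It has the stability property required in \S\ref{S:fibre}, because algebraic differential
operators are $G_c$-finite. The action of $G_c$ on $\cT$ extends to an algebraic representation $\rho$ of $\bG$. For
$g\notin G_c$, the density $\rho(g)\omega$ must be distinguished from the translate $g\omega$.

For $m'\in M^\dagger$ and $\omega\in\cT$, put
\[\lambda_{m',\omega}(v)=\langle S(v,m'),\omega\rangle\qquad(v\in V_K).\]
By Lemma \ref{L:equivariant}, this functional is $K$-finite. So it extends continuously to $V$.

\begin{lemma}\label{L:FJ}
For $v\in V_K$ and $p\in\exp\fs_0$, we have
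\[\langle S(v,m'),p\omega\rangle=\lambda_{m',\rho(p)^{-1}\omega}\bigl(\pi(p)^{-2}v\bigr).\]
\end{lemma}

\begin{proof}
Fix $m'$. The smooth functions $\Phi_{v,\omega}(g)=\langle S(v,m'),g\omega\rangle$ on $\bG$ satisfy
\begin{equation}\label{Eq:Phi}
\ell_\xi\Phi_{v,\omega}=\Phi_{\xi v,\omega}\quad(\xi\in\fg),\qquad
\Phi_{v,\omega}(gu)=\Phi_{v,u\omega}(g)\quad(u\in G_c).
\end{equation}
We first show that they are real analytic. Let $\omega$ range over a finite-dimensional $G_c$-stable space. Then
$\Phi_{v,\cdot}$ is a section of a homogeneous vector bundle on $\bG/G_c$. Let $\{\xi_j\}$ be an orthonormal basis of the
Hermitian matrices in $\fg$ for the trace form, and put $\Omega=\sum\xi_j^2\in\cZ(\fg)$. If $\partial_\xi$ denotes the real
left-invariant vector field given by $\xi$, then
\[\ell(\Omega)=r(\Omega)=\tfrac14\sum_j\bigl(\partial_{\xi_j}-\sqrt{-1}\,\partial_{\sqrt{-1}\xi_j}\bigr)^2.\]
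The fields $\partial_{\sqrt{-1}\xi_j}$ are tangent to the fibres of $\bG\to\bG/G_c$. So $\ell(\Omega)$ acts on the bundle as an
elliptic operator with analytic coefficients. A nonzero polynomial in $\Omega$ kills $v$, hence $\Phi_{v,\omega}$ is analytic.

Let $p=e^\xi$ with $\xi\in\fs_0$. Consider $\Phi_{v,\omega}(e^{w\xi})$ for $w=t+\sqrt{-1}\tau$. We have
$\partial_t=2\partial_w+\sqrt{-1}\partial_\tau$, and $e^{\sqrt{-1}\tau\xi}\in G_c$. So \eqref{Eq:Phi} gives
\[\frac{d}{dt}\Phi_{v,\omega}(e^{t\xi})=-2\Phi_{\xi v,\omega}(e^{t\xi})-\Phi_{v,\rho(\xi)\omega}(e^{t\xi}).\]
The functions $\lambda_{m',\rho(e^{-t\xi})\omega}(\pi(e^{-2t\xi})v)$ satisfy the same relations and have the same values at
$t=0$. They are analytic, since $K$-finite matrix coefficients are. The two families therefore have the same Taylor series at
$t=0$, and they agree for all real $t$.
\end{proof}

The next lemma is Mostow's decomposition \cite{Mostow2}. We recall the formulas to show that it is semialgebraic. Here it is
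essential that $H$ is stable under $\theta$.

\begin{lemma}\label{L:Mostow}
There are continuous semialgebraic maps $k:\bH\to\bK_H$, $p:\bH\to\exp\fs_0$ and $u:\bH\to G_c$ with $z=k(z)p(z)u(z)$.
\end{lemma}

\begin{proof}
The positive definite Hermitian matrices in $\bH$ are the exponentials of the Hermitian matrices in $\fh$. This set is stable
under $\theta$, under real powers, and under $(x,y)\mapsto xyx$. Put $x=zz^*$ and $y=\theta(x)$. The matrix
\[m=x^{1/2}(x^{-1/2}yx^{-1/2})^{1/2}x^{1/2}\in\bH\]
is the unique positive definite solution of $mx^{-1}m=y$. That equation is equivalent to $my^{-1}m=x$, so $\theta(m)=m$. Put
\[k=m^{1/2},\qquad p=(k^{-1}xk^{-1})^{1/2},\qquad u=p^{-1}k^{-1}z.\]
Then $\log k\in\fh\cap\fk$ and $uu^*=1$. Also $\theta(p^2)=k^{-1}yk^{-1}=kx^{-1}k=p^{-2}$. Thus $\log p$ is both Hermitian and
symmetric, so it lies in $\fs_0$.
\end{proof}

Call a map \emph{locally bounded} if each point has a neighbourhood with relatively compact image. A \emph{coefficient function}
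on a semialgebraic set $A$ is a map $F$ from $A$ to the continuous dual of $V$ which is a finite sum of maps of the form
\begin{equation}\label{Eq:coefficient}
F(z)(v)=\gamma(z)\,\lambda\bigl(\pi(g(z))v\bigr).
\end{equation}
Here $\lambda$ is a $K$-finite continuous functional, and $\gamma:A\to\C$ and $g:A\to G$ are semialgebraic and locally bounded.

\begin{proposition}\label{P:coefficient}
Let $\Sigma$ be a finite set of irreducible representations of $K_H$, and let $V_K(\Sigma)$ be the sum of the corresponding
isotypic components of $V_K$. Given $m'\in M^\dagger$ and $\omega\in\cT$, there is a coefficient function $F$ on $\bH$ such that
\[\langle S(v,m'),z\omega\rangle=F(z)(v)\qquad(z\in\bH,\ v\in V_K(\Sigma)).\]
\end{proposition}

\begin{proof}
Write $z=kpu$ as in Lemma \ref{L:Mostow}. By Lemmas \ref{L:equivariant} and \ref{L:FJ},
\[\langle S(v,m'),z\omega\rangle=\lambda_{k^{-1}m',\,\rho(p^{-1}u)\omega}\bigl(\pi(p)^{-2}k^{-1}v\bigr).\]
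The vectors $k^{-1}m'$ and $\rho(p^{-1}u)\omega$ stay in fixed finite-dimensional spaces, and their coordinates are continuous
semialgebraic functions of $z$. The image of $K_H$ spans $\bigoplus_{\tau\in\Sigma}\operatorname{End}(\tau)$. So there are
finitely many elements $k_j\in K_H$ and regular functions $c_j$ on $\bK_H$ with
\[k^{-1}v=\sum_jc_j(k)\pi(k_j)v\qquad(k\in\bK_H,\ v\in V_K(\Sigma)).\]
Substituting these expansions gives $F$.
\end{proof}

\section{Meromorphic continuation of integrals of matrix coefficients}\label{S:continuation}

We use the theorem of Atiyah \cite{Atiyah} and of Bernstein and Gelfand \cite{Bernstein-Gelfand} on complex powers in the
following semialgebraic form. The argument is theirs.

\begin{lemma}\label{L:powers}
Let $A$ be a bounded semialgebraic subset of a smooth real affine variety $T$. Let $f_0,\dots,f_r$ be positive semialgebraic
functions on $A$. Assume that $f_0$ is bounded, and that $f_j^{\pm1}\leq Cf_0^{-N}$ for $j\geq1$ and some $C,N$. Then for
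$\nu_j\in\C$ and $n_j\in\mathbb{Z}_{\geq0}$, the functions
\[1_A\,f_0^s\prod_{j\geq1}f_j^{\nu_j}(\log f_j)^{n_j}\qquad(\Re s\gg0)\]
continue to a meromorphic family of distributions on $T$, defined for all $s\in\C$.
\end{lemma}

\begin{proof}
After removing a subset of smaller dimension, we may assume that $A$ is open and the $f_j$ are analytic. Apply Hironaka's
resolution to the Zariski closure of the graph of $(f_0,\dots,f_r)$ in $T\times(\mathbb{P}^1)^{r+1}$. Arrange that the zeros and
poles of the $f_j$, the boundary of the graph, and the critical locus of the map to $T$ lie in a divisor with normal crossings.
In local coordinates $x_l$, the domain of integration is then a union of orthants up to a null set, and each $f_j$ is a Laurent
monomial times a unit.

On such an orthant, the hypotheses show that the exponents $a_l$ of $f_0$ are nonnegative. They also show that a variable with
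$a_l=0$ occurs in none of the other monomials. By a partition of unity, the pairing with a test density is therefore a finite sum
of integrals
\[\int_{x_l>0}h(x,s)\prod_{a_l>0}x_l^{a_ls+b_l}(\log x_l)^{c_l}\,dx.\]
Here $h$ is smooth and compactly supported in $x$, entire in $s$, and depends continuously on the test density. Integration by
parts gives the continuation.
\end{proof}

\begin{proposition}\label{P:continuation}
Let $U$ be a smooth connected affine variety, $f\neq0$ a regular function on $U$, and $\phi$ a test density on $U$. Let $F$ be a
coefficient function on $U_f=\{f\neq0\}$. Then the integrals
\[\Lambda_s(v)=\int_{U_f}|f(y)|^{2s}F(y)(v)\,\phi(y)\qquad(v\in V)\]
converge absolutely in a right half-plane independent of $v$, and they continue meromorphically to $\C$. Each Laurent coefficient
at $s=0$ is a continuous functional of $v$.
\end{proposition}

\begin{proof}
We may assume that $F$ is a single term \eqref{Eq:coefficient}. By Casselman's subrepresentation theorem
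(\cite[\S 4.2]{Wallach1}), the contragredient of $V_K$ embeds in the representation induced from a finite-dimensional
representation $\sigma$ of a minimal parabolic subgroup. Thus $\lambda$ corresponds to a $K$-finite function
$\tilde\lambda:G\to V_\sigma$, and
\[\tilde\lambda(kan)=\sigma(an)^{-1}\tilde\lambda(k)\]
in Iwasawa coordinates. Let $I$ be the smooth dual principal series, realized on $K$. By the Casselman--Wallach theorem, the
surjection $I_K\to V_K$ extends to a continuous surjection $q:I\to V$. We have
\[\lambda(\pi(g)q\psi)=\int_K\langle\tilde\lambda(gk),\psi(k)\rangle\,dk\qquad(\psi\in I).\]

The Iwasawa decomposition is semialgebraic. The entries of $\tilde\lambda(k)$ and $\sigma(n)$ are polynomials, and those of
$\sigma(a)$ are exponential polynomials in $\log a$. So each coordinate of $\gamma(y)\tilde\lambda(g(y)k)$ is a finite sum of
functions
\[\gamma_0(y,k)\prod_ja_j(y,k)^{\nu_j}\bigl(\log a_j(y,k)\bigr)^{n_j}.\]
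Here $a_j>0$, and the functions $\gamma_0$ and $a_j^{\pm1}$ are semialgebraic and locally bounded on $U_f\times K$. We may also
assume $\gamma_0\geq1$. Indeed, we can take real and imaginary parts, and write a real function $\gamma_0$ as
$(1+|\gamma_0|+\gamma_0)-(1+|\gamma_0|)$.

Let $C\subset U$ be a compact semialgebraic neighbourhood of the support of $\phi$, and put $A=(C\cap U_f)\times K$. Let $h$ be a
locally bounded semialgebraic function on $U_f\times K$. The supremum of $|h|$ on $A\cap\{|f|\geq t\}$ is finite for $t>0$, and it
is semialgebraic in $t$. Hence $|h|$ is bounded on $A$ by a constant times a negative power of $|f|$.

So Lemma \ref{L:powers} applies on $U\times K$ with $f_0=|f|^2$. Evaluate the resulting distributions on the coordinates of
$\phi(y)\psi(k)\,dk$. This gives the convergence and the continuation of $\Lambda_s(q\psi)$, with Laurent coefficients continuous in
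$\psi$. These coefficients vanish on $\ker q$. By the open mapping theorem they are continuous on $V$.
\end{proof}

\section{The comparison theorem for reductive subgroups}

\subsection{Comparison of homology}

We now allow $G$ and $H$ to be disconnected. Let $L$ be $\{1\}$ or $K_H$. The standard complexes
\[C_i(\fh,L;V)=\bigl(\textstyle\bigwedge^i(\fh/\mathfrak{l})\otimes V\bigr)^L,\qquad
C^i(\fh,L;V)=\Hom_L\bigl(\textstyle\bigwedge^i(\fh/\mathfrak{l}),V\bigr)\]
consist of Fr\'echet spaces. They contain the corresponding complexes for $V_K$ as dense subcomplexes.

\begin{theorem}\label{T:comparison}
Let $G$ be a real linear reductive group, $H$ a reductive subgroup, and $V$ a Casselman--Wallach representation of $G$. Let $L$ be
$\{1\}$ or $K_H$. Then for every $i\geq0$ the maps
\[H_i(\fh,L;V_K)\to\overline{H}_i(\fh,L;V),\qquad H^i(\fh,L;V_K)\to\overline{H}{}^i(\fh,L;V)\]
to the Hausdorff quotients are injective. In particular, $V_K\cap\overline{\fh V}=\fh V_K$.
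\end{theorem}

\begin{proof}
The complexes for $L$ are direct summands of those for its identity component, by averaging over the component group. So we may
assume that $G$ and $H$ are connected. As $\fh$ is unimodular, Poincar\'e duality then identifies the chain complexes with the
cochain complexes. Let $c\in C^i(\fh,L;V_K)$ be a cocycle that is not a coboundary. It suffices to find a continuous functional on
$C^i(\fh,L;V)$ that vanishes on coboundaries and not on $c$.

First, we construct the functional on $C^i(\fh,L;V_K)$. Take $X=\bG$, $M$ and $\cT$ as in \S\ref{S:HC}. The variety
$Z=\bL\backslash\bH$ is smooth, connected and affine. Consider the smooth surjections
\[a:\bH\times X\to X,\quad(z,x)\mapsto zx,\qquad\qquad\varpi:\bH\times X\to Z\times X.\]
Since $M$ is $\bL$-equivariant, $a^*M$ descends along $\varpi$. That is, $a^*M=\varpi^*\cP_0$ for a regular holonomic module
$\cP_0$ on $Z\times X$.

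The map $(z,x)\mapsto(z,zx)$ is an automorphism, so $a^*M=\cO(\bH)\otimes M$. For $\xi\in\fh$, the vector field $\ell_\xi$ on the
factor $\bH$ acts on this module by
\[\ell_\xi(\varphi\otimes m)=\ell_\xi\varphi\otimes m+\varphi\otimes\xi m.\]
Forms on $Z$ are the $\bL$-basic forms on $\bH$. Writing them in the frame $\ell_\xi$, we obtain
\[\DR^\bullet=C^\bullet(\fh,L;\cO(\bH)\otimes M).\]
The constants are a direct summand of the $\bH$-module $\cO(\bH)$, and $V_K$ is a direct summand of $M$. Hence
$C^\bullet(\fh,L;V_K)$ is a direct summand of $\DR^\bullet$, and $c$ is not exact in $\DR^\bullet$. By Propositions
\ref{P:detect} and \ref{P:regular}, some finite sum $\eta$ of regular elementary functionals vanishes on coboundaries and satisfies
$\eta(c)\neq0$.

Second, we show that each regular elementary functional \eqref{Eq:elementary} is continuous, for the topology of $V$, on the
$K_H$-invariant cochains $b\in C^i(\fh,L;V_K)$. Let $b_J\in V_K$ be the components of $b$ in a basis of $\bigwedge^i\fh^*$. They lie
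in $V_K(\Sigma)$, where $\Sigma$ is the set of $K_H$-types of $\bigwedge^i\fh$.

Let $\tilde U\subset\bH$ be the preimage of $U_f=U\cap Z$. Lift the $i$-vector field that defines $\iota$ to the affine variety
$\tilde U$. This gives functions $\varphi_J\in\cO(\tilde U)$, independent of $b$, with
\[\varpi^*(\iota b)=\sum_J\varphi_J\otimes b_J.\]
By Lemma \ref{L:pullback} we have $\varpi^*\cP_0^\dagger=a^*M^\dagger$, compatibly with the pairings. So we can write
$\varpi^*m'=\sum_j\varphi_j'\otimes m_j'$ with $\varphi_j'\in\cO(\tilde U)$ and $m_j'\in M^\dagger$.

Let $T_b$ be the distribution on $U$ obtained by pairing $S(\iota b,m')$ with $\omega$ in the variable $x$. Its pullback to $\tilde U$
is the smooth function
\[z\longmapsto\sum_{J,j}\varphi_J(z)\,\overline{\varphi'_j(z)}\,\langle S(b_J,m'_j),z\omega\rangle.\]
By semialgebraic choice, $\bH\to Z$ has a semialgebraic section that minimizes $\|z\|+\|z^{-1}\|$ on each fibre. This section is
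locally bounded, because continuous local sections exist. Compose with it and apply Proposition \ref{P:coefficient}. We obtain
coefficient functions $F_J$ on $U_f$, independent of $b$, such that
\[T_b(y)=\sum_JF_J(y)(b_J)\qquad(y\in U_f).\]

Let $\chi$ be a smooth function on $\R$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. The distribution $T_b$ has some finite
order $N$ near the support of $\phi$. For $\Re s\gg0$, the functions $\chi(|f|^2/\varepsilon)|f|^{2s}$ tend to $|f|^{2s}$ in $C^N$ on
compact sets as $\varepsilon\to0$. Therefore
\[\langle|f|^{2s}S(\iota b,m'),\phi\boxtimes\omega\rangle=\sum_J\int_{U_f}|f(y)|^{2s}F_J(y)(b_J)\,\phi(y)\]
for $\Re s\gg0$. Continue both sides to $s=0$. By regularity, the constant term on the left is the value of our functional at $b$. By
Proposition \ref{P:continuation}, the constant term on the right is continuous in the vectors $b_J\in V$.

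Finally, let $e$ be the operator of averaging over $K_H$. It is a continuous endomorphism of the complex $C^\bullet(\fh,L;V)$, equal to
the identity if $L=K_H$. It induces the identity on $H^i(\fh,L;V_K)$, since $K_H$ is connected and its Lie algebra acts trivially on
cohomology. So $\eta(ec)=\eta(c)\neq0$. By the second step, $\eta\circ e$ extends continuously to $C^i(\fh,L;V)$. The extension vanishes
on all coboundaries, because $C^{i-1}(\fh,L;V_K)$ is dense in $C^{i-1}(\fh,L;V)$.
\end{proof}

\subsection{Branching multiplicities and automatic continuity}

Write $\Hom_H$ for continuous intertwining operators. Restriction to $K$-finite vectors embeds $\Hom_H(V,W)$ in
$\Hom_{\fh,K_H}(V_K,W_{K_H})$.

\begin{theorem}\label{T:branching}
Let $H\to G$ be an algebraic homomorphism of real linear reductive groups that commutes with $\theta$, for example the inclusion of a
reductive subgroup. Let $V$ and $W$ be Casselman--Wallach representations of $G$ and $H$.
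\begin{enumerate}
\item[(i)] Let $T\in\Hom_{\fh,K_H}(V_K,W_{K_H})$, and let $F\subset V_K$ be finite-dimensional. Then some $T'\in\Hom_H(V,W)$ agrees
with $T$ on $F$.
\item[(ii)] $\dim\Hom_H(V,W)=\dim\Hom_{\fh,K_H}(V_K,W_{K_H})$ in $\mathbb{Z}_{\geq0}\cup\{\infty\}$.
\item[(iii)] The two spaces in (ii) are equal if and only if this dimension is finite.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\widetilde W$ be the Casselman--Wallach contragredient of $W$. Then $V\widehat\otimes\widetilde W$ is a Casselman--Wallach
representation of $G\times H$, and the graph of $H\to G$ is a reductive subgroup of $G\times H$. Put
\[E=H_0(\fh,K_H;V_K\otimes\widetilde W_{K_H}).\]
Since $W$ is admissible, $\Hom_{\fh,K_H}(V_K,W_{K_H})$ is the algebraic dual $E^*$.

Under this identification, $\Hom_H(V,W)$ is the space of continuous invariant functionals on $V\widehat\otimes\widetilde W$. Indeed, such
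a functional is bounded in the second variable by the norm of some Hilbert globalization of $\widetilde W_{K_H}$. So it defines a
continuous $H$-map from $V$ to the dual Hilbert globalization of $W_{K_H}$. That map sends $V$ continuously into the space of smooth
vectors, which is $W$ by the Casselman--Wallach theorem.

By Theorem \ref{T:comparison} and the Hahn--Banach theorem, $\Hom_H(V,W)$ separates the points of $E$. It therefore maps onto the dual of
every finite-dimensional subspace of $E$. This gives (ii), and it gives equality of the two spaces when $E$ is finite-dimensional. For
(i), note that all homomorphisms send $F$ into one finite sum of $K_H$-isotypic components of $W$. So agreement on $F$ amounts to
agreement on a finite-dimensional subspace of $E$.

Suppose that $E$ is infinite-dimensional. Choose $w_1,w_2,\ldots\in V_K\otimes\widetilde W_{K_H}$ with linearly independent images in
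$E$. Let $p_1\leq p_2\leq\cdots$ be seminorms that define the topology of $V\widehat\otimes\widetilde W$. Some element of $E^*$ takes the
value $1+jp_j(w_j)$ on $w_j$ for every $j$, and it is not continuous. This proves (iii).
\end{proof}

There is a similar statement in higher degrees. The space $\Ext^i_{\fh,K_H}(V_K,W_{K_H})$ is the dual of
$H_i(\fh,K_H;V_K\otimes\widetilde W_{K_H})$. By Theorem \ref{T:comparison}, the classes of cocycles that are continuous on
$V\widehat\otimes\widetilde W$ are weakly dense in it. They exhaust it when it is finite-dimensional.

\begin{corollary}\label{C:theta}
Let $H_1$ and $H_2$ be commuting reductive subgroups of $G$, and put $K_j=K\cap H_j$. Let $V$, $W_1$ and $W_2$ be Casselman--Wallach
representations of $G$, $H_1$ and $H_2$. Then the spaces
\[\Hom_{H_1\times H_2}(V,W_1\widehat\otimes W_2)\quad\text{and}\quad
\Hom_{\fh_1\oplus\fh_2,K_1\times K_2}\bigl(V_K,(W_1)_{K_1}\otimes(W_2)_{K_2}\bigr)\]
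have the same dimension in $\mathbb{Z}_{\geq0}\cup\{\infty\}$. In particular, $V$ and $V_K$ define the same correspondence between the
irreducible representations of $H_1$ and those of $H_2$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{T:branching} to the multiplication map $H_1\times H_2\to G$.
\end{proof}

Our result can also be combined with the parabolic case.

\begin{corollary}\label{C:parabolic}
Let $Q=L_QN_Q$ be a real parabolic subgroup of $G$ with $\theta$-stable Levi subgroup $L_Q$, and let $H$ be a reductive subgroup of
$L_Q$. Let $V$ and $W$ be Casselman--Wallach representations of $G$ and $H$, and let $N_Q$ act trivially on $W$. Then, in
$\mathbb{Z}_{\geq0}\cup\{\infty\}$,
\[\dim\Hom_{HN_Q}(V,W)=\dim\Hom_{\fh+\mathfrak{n}_Q,K_H}(V_K,W_{K_H}).\]
\end{corollary}

\begin{proof}
The space $V/\overline{\mathfrak{n}_QV}$ is the Casselman--Wallach globalization of the Harish-Chandra module
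$V_K/\mathfrak{n}_QV_K$ of $L_Q$ (\cite[Theorem 13.1]{CWYZ}). Apply Theorem \ref{T:branching} to it.
\end{proof}

\subsection{Existence of intertwining operators}

Theorem \ref{T:branching} lets us prove the existence of continuous operators by commutative algebra. Let
$\AV(V)\subset\fk^\perp\subset\fg^*$ be the associated variety of $V_K$, that is, the support of $\gr V_K$ for a $K$-stable good
filtration.

\begin{theorem}\label{T:existence}
Let $H$ be a reductive subgroup of $G$, and let $V$ be a Casselman--Wallach representation of $G$. Suppose that $\AV(V)\cap\fh^\perp$
contains a point $\xi\neq0$ whose $\bH$-orbit is closed and whose stabilizer in $\bH$ is trivial. Then $\Hom_H(V,W)$ is
infinite-dimensional for every nonzero Casselman--Wallach representation $W$ of $H$.
\end{theorem}

\begin{proof}
Replace $(G,V,\xi)$ by $(G\times H,V\widehat\otimes\widetilde W,(\xi,0))$. By Theorem \ref{T:branching}, it then suffices to show that
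$E=H_0(\fh,K_H;V_K)$ is infinite-dimensional. Put $\fs_H=\fs\cap\fh$. The good filtration induces a filtration of
$C_\bullet(\fh,K_H;V_K)$. The graded complex consists of the $K_H$-invariants in the Koszul complex of $\fs_H$ acting on $\gr V_K$. Let
$\mathcal{K}_j$ be the homology of this Koszul complex. It is a coherent sheaf on $(\fk+\fh)^\perp$.

Let $\Xi\subset\fg^*$ be the closed cone consisting of $0$ and the points with nonzero stabilizer in $\fh$. For
$\zeta\in(\fk+\fh)^\perp$ outside $\Xi$, the action map
\[\bK\times(\fk+\fh)^\perp\longrightarrow\fk^\perp\]
is smooth at $(1,\zeta)$. Indeed, suppose that $y\in\fs$ annihilates the image of the differential. Then $y\in\fs_H$ and
$\zeta([\fk,y])=0$. Since also $\zeta([\fs,y])=0$, the element $y$ stabilizes $\zeta$, so $y=0$. By equivariance, the derived pullback of
$\gr V_K$ along the action map has homology $\cO(\bK)\otimes\mathcal{K}_j$. By flatness, $\mathcal{K}_1$ is therefore supported in $\Xi$.

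The closed sets $\bH\xi$ and $\Xi$ are disjoint and $\bH$-stable. So there is a homogeneous $\bH$-invariant polynomial $\varphi$ of positive
degree that vanishes on $\Xi$ and not at $\xi$. A power of $\varphi$ kills $\mathcal{K}_1$. The symmetrization of $\varphi$ lies in
$\cU(\fg)^{\bH}$ and acts on the filtered complex, so $\varphi$ commutes with all differentials of its spectral sequence. Hence each element
of the kernel of the surjection $\mathcal{K}_0^{K_H}\to\gr E$ is killed by a power of $\varphi$.

The orbit $\bK_H\xi$ is closed and free. Restriction to it shows that $\mathcal{K}_0^{K_H}$ maps onto the fibre of $\gr V_K$ at $\xi$. This
fibre is nonzero, and $\varphi$ acts invertibly on it. So some element of $\gr E$ is killed by no power of $\varphi$. As $\varphi$ has positive
degree, $\gr E$ is infinite-dimensional.
\end{proof}

\begin{example}
Let $H=\mathrm{PGL}(n,\R)$ with $n\geq3$. Let $V_1,\dots,V_r$ be infinite-dimensional Casselman--Wallach representations of $H$, with
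$r\geq2n$. Then $\Hom_H(V_1\widehat\otimes\cdots\widehat\otimes V_r,W)$ is infinite-dimensional for every irreducible Casselman--Wallach
representation $W$, unitary or not.

To see this, identify $\fs_H^*$ with the traceless symmetric matrices, an irreducible representation of $\mathrm{SO}(n,\C)$. Each $\AV(V_j)$ is
a nonzero closed invariant cone. So it contains the highest weight vectors, which are the matrices $x\,{}^tx$ with ${}^tx\,x=0$. Choose a basis
$x_1,\dots,x_n$ of $\C^n$ with ${}^tx_j\,x_l=1-\delta_{jl}$, and put $\xi_j=x_j\,{}^tx_j$. These matrices generate the full matrix algebra.
Hence the point
\[\xi=(\xi_1,\dots,\xi_n,-\xi_1,\dots,-\xi_n,0,\dots,0)\]
has closed orbit and trivial stabilizer under simultaneous conjugation. Its components sum to zero, so Theorem \ref{T:existence} applies to the
diagonal subgroup of $H^r$.
\end{example}

\end{document}
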